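\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\rr}{\mathrm{r}}
\newcommand{\br}{\underline{\mathrm{r}}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}

\begin{document}

\title{Tensor powers fall below the generic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A general $n\times n\times n$ tensor has border rank about $n^2/3$. We prove that for large $n$ and every tensor $T$ of this format, the rank of $T^{\otimes k}$, as a tensor of order $3k$, grows at most like $n^{1.95k}$. The same saving occurs in every order and for Waring rank. Consequently, lower bounds which multiply under tensor products cannot define secant varieties in general, whether or not they come from vector bundles. We also show that every tight tensor has rank $O(n^{1.99})$.
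\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be an algebraically closed field of characteristic zero, and let $X\subseteq\PP W$ be a projective variety which spans $\PP W$. The rank $\rr_X(F)$ of $F\in W$ is the least number of points of $X$ whose span contains $F$. The secant variety $\sigma_r(X)$ is the closure of the set of points of rank at most $r$, and the border rank $\br_X(F)$ is the least $r$ with $[F]\in\sigma_r(X)$. For the Segre variety in $\PP(V_1\otimes\dots\otimes V_d)$ these are the usual ranks of tensors of order $d$, and we drop the subscript.

The power $F^{\otimes k}$ lies in the ambient space of the Segre product $X^k\subseteq\PP(W^{\otimes k})$. Following Christandl, Gesmundo and Jensen \cite{CGJ}, the \emph{tensor asymptotic rank} of $F$ is
\[
  \rr_X^{\otimes}(F)=\lim_{k\to\infty}\rr_{X^k}(F^{\otimes k})^{1/k}=\inf_k\,\rr_{X^k}(F^{\otimes k})^{1/k}.
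\]
In particular, if $T$ is a tensor of order $d$, then $T^{\otimes k}$ is treated as a tensor of order $dk$. This invariant lies between the border rank and the bounds obtained from the standard equations of secant varieties.

\begin{proposition}[{\cite[Proposition 20]{CJZ}, \cite[Proposition 6.2]{CGJ}}]\label{prop:sandwich}
Let $j\colon W\to A\otimes B$ be a linear map whose values on $X$ are matrices of rank at most $e$. Then for all $F\in W$
\[
  \frac{\rank j(F)}{e}\ \le\ \rr_X^{\otimes}(F)\ \le\ \br_X(F).
\]
\end{proposition}

The two ends are far apart. Ga\l{}\k{a}zka \cite{Gal} showed that if $j$ comes from a vector bundle, then the left end is at most the cactus rank of $F$, that is, the least length of a finite subscheme of $X$ whose span contains $F$. For smooth $X$ this holds for every $j$, see \cite{Buc} and the related barrier in \cite{EGOW}. For a general $n\times n\times n$ tensor, the best value of the left end is between $2n-2$ and $2n-1$ by \cite{Lov}, while the right end is about $n^2/3$.

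We ask where $\rr^{\otimes}$ lies in this gap. The answer measures how much of the gap persists in tensor powers, and so how much of it a multiplicative method could ever detect. The right inequality is known to be strict in some cases.

\begin{example}[\cite{CGJ}]
There is a $3\times3\times3$ tensor $T$ with $\br(T)=5$ and $\br(T^{\otimes2})\le24$. It is obtained from a line which meets both the Segre variety and, in two further points, its fourth secant variety. More examples of this kind are given in \cite{BBGOV}.
\end{example}

We know of no earlier bound of order $o(n^2)$ for general $n\times n\times n$ tensors. Our main result lowers the exponent, for all tensors at once.

\begin{theorem}\label{thm:main}
For each $d\ge3$ there is $n_0(d)$ such that for every $n\ge n_0(d)$ and every $T\in(\K^n)^{\otimes d}$
\[
  \rr^{\otimes}(T)\le n^{d-1-1/20}.
\]
More precisely, $\rr(T^{\otimes k})\le n^{(d-1-1/20)k}$ for some $k\le n^{1/3}$ independent of $T$.
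\end{theorem}

Section \ref{sec:proof} contains the proof. The theorem should be distinguished from the known bounds for Kronecker powers \cite{Str,BCK}. There the $k$ copies of each factor are merged into one factor, so many more tensors have rank one, and the resulting asymptotic rank is only a lower bound for $\rr^{\otimes}$.

Theorem \ref{thm:main} yields a barrier which assumes nothing about a method except that it multiplies.

\begin{corollary}\label{cor:barrier}
Let $\mu$ be a non-negative function on tensors of all orders with
\[
  \mu(T)\le\rr(T),\qquad \mu(T\otimes T')\ge\mu(T)\,\mu(T').
\]
Let $X=(\PP^{n-1})^d$ be the Segre variety, with $d\ge3$ and $n\ge n_0(d)$. If $n^{d-1-1/20}\le r\le n^{d-1}/d$, then $\mu\le r$ on all of $(\K^n)^{\otimes d}$, although $\sigma_r(X)$ is a proper subvariety.
\end{corollary}

\begin{proof}
We have $\mu(T)^k\le\rr(T^{\otimes k})$, so $\mu(T)\le\rr^{\otimes}(T)\le r$. The cone over $\sigma_r(X)$ has dimension at most $r(dn-d+1)<n^d$.
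\end{proof}

In Section \ref{sec:analogues} we transfer Theorem \ref{thm:main} to Veronese varieties. We also turn the length estimate behind the cactus barrier into rank decompositions, and deduce that tight tensors have subquadratic rank without taking any powers. Our bounds remain far from the cactus rank, and we end with questions about the remaining gap.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We write $[k]=\{1,\dots,k\}$. For tensors $S,S'$ of order $d$, the Kronecker product $S\boxtimes S'$ is their tensor product with corresponding factors merged, so it has order $d$. We write $S\le S'$ if $S$ is obtained from $S'$ by applying a linear map to each factor. Rank is monotone under $\le$ and submultiplicative under $\boxtimes$. For $S\in V_1\otimes\dots\otimes V_d$, the direct sum of $k$ copies is denoted $S^{\oplus k}\in V_1^k\otimes\dots\otimes V_d^k$.

The first step converts decompositions of direct sums into decompositions of tensor powers.

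\begin{proposition}\label{prop:transfer}
Suppose $T=T_1+\dots+T_k$ in $V_1\otimes\dots\otimes V_d$, and $\rr(T_c^{\oplus k})\le r$ for each $c\in[k]$. Then
\[
  \rr(T^{\otimes k})\le(2^{d+2}r)^k.
\]
\end{proposition}

\begin{proof}
Expand $T^{\otimes k}$ and collect the terms having the same multiset of indices. This writes $T^{\otimes k}$ as a rational linear combination of $\binom{2k-1}{k}\le4^k$ tensors
\[
  \Sigma=\sum_{\pi\in\mathfrak S_k}S_{\pi(1)}\otimes\dots\otimes S_{\pi(k)},
  \qquad S_1,\dots,S_k\in\{T_1,\dots,T_k\}.
\]
It is enough to show that $\rr(\Sigma)\le2^{dk}r^k$.

Decompose $S_c^{\oplus k}=\sum_{s=1}^r v_{c,s,1}\otimes\dots\otimes v_{c,s,d}$, and let $v_{c,s,l}^i\in V_l$ be the $i$-th component of $v_{c,s,l}\in V_l^k$. Then
\begin{equation}\label{eq:components}
  \sum_{s=1}^r v_{c,s,1}^{i_1}\otimes\dots\otimes v_{c,s,d}^{i_d}=
  \begin{cases}S_c&\text{if }i_1=\dots=i_d,\\0&\text{otherwise.}\end{cases}
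\end{equation}
Label the $dk$ factors of $\Sigma$ by pairs $(i,l)\in[k]\times[d]$. For $\mathbf s=(s_1,\dots,s_k)\in[r]^k$ and $l\in[d]$, define a tensor on the factors $(1,l),\dots,(k,l)$ by
\[
  Q_{\mathbf s,l}=\sum_{\pi\in\mathfrak S_k}\ \bigotimes_{i=1}^k v^i_{\pi(i),s_{\pi(i)},l}
  =\sum_{J\subseteq[k]}(-1)^{k-|J|}\bigotimes_{i=1}^k\Bigl(\sum_{c\in J}v^i_{c,s_c,l}\Bigr).
\]
The second equality is inclusion--exclusion, as in Ryser's formula for the permanent \cite{Rys}. It gives $\rr(Q_{\mathbf s,l})\le2^k$. So it remains to check that
\[
  \Sigma=\sum_{\mathbf s\in[r]^k}Q_{\mathbf s,1}\otimes\dots\otimes Q_{\mathbf s,d}.
\]
Expand the right side, using a permutation $\pi_l$ in $Q_{\mathbf s,l}$, and fix $\pi_1,\dots,\pi_d$. The index $s_c$ occurs exactly in the $d$ factors $(\pi_l^{-1}(c),l)$. Hence the sum over $\mathbf s$ is a tensor product of $k$ sums of the form \eqref{eq:components}, the $c$-th of which has $i_l=\pi_l^{-1}(c)$. This product vanishes unless all the $\pi_l$ equal one permutation $\pi$. In that case it is $S_{\pi(1)}\otimes\dots\otimes S_{\pi(k)}$.
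\end{proof}

\begin{remark}
Splitting the first factor of $T\in(\K^n)^{\otimes d}$ into $k$ parts gives summands of rank at most about $n^{d-1}/k$. With the trivial bound for direct sums, Proposition \ref{prop:transfer} then gains nothing. Rank is not additive \cite{Shi}, and we need additivity to fail by a power of $n$, for arbitrary summands. The next three propositions provide this.
\end{remark}

Fix an integer $\delta$ and an even integer $w$ with $2\le w\le\delta$, and put
\[
  m=\binom{\delta}{w},\qquad \rho=\sum_{i\le w/2}\binom{\delta}{i}.
\]
The following way of cancelling signs against a matrix of low rank is adapted from the work of Hrube\v{s} on sums of squares \cite{Hru}.

\begin{proposition}\label{prop:operators}
There are a vector space $H$ of dimension $2^\delta$, invertible operators $A_u,B_u$ on $H$ indexed by $u\in\Z/m$, and an $m\times m$ matrix $P$ of rank at most $\rho$, such that
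\[
  P_{uv}\,(A_uB_v+B_vA_u)=\begin{cases}2A_uB_u&\text{if }u=v,\\0&\text{if }u\ne v.\end{cases}
\]
The $A_u$ have a common eigenbasis, and so do the $B_u$.
\end{proposition}

\begin{proof}
List the vectors in $\{0,1\}^\delta$ with exactly $w$ ones as $\xi_u$, $u\in\Z/m$. Let $H$ have basis $e_x$, $x\in(\Z/2)^\delta$, and set
\[
  A_ue_x=(-1)^{\langle\xi_u,x\rangle}e_x,\qquad B_ue_x=e_{x+\xi_u},\qquad
  P_{uv}=\prod_{t=0}^{w/2-1}\frac{\langle\xi_u,\xi_v\rangle-2t}{w-2t},
\]
where $\langle\xi_u,\xi_v\rangle$ is computed in $\Z$. Each of the two families consists of commuting involutions, so it has a common eigenbasis. We have $A_uB_v=(-1)^{\langle\xi_u,\xi_v\rangle}B_vA_u$.

Suppose $u\ne v$. Either $\langle\xi_u,\xi_v\rangle$ is odd and the two operators anticommute, or it is even and less than $w$, and $P_{uv}=0$. If $u=v$, the operators commute and $P_{uu}=1$.

Each column of $P$ is a polynomial of degree at most $w/2$ in $\xi_u$. It therefore lies in the span of the $\rho$ square-free monomials of degree at most $w/2$.
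\end{proof}

Let $q$ and $n$ be positive integers with $q^2\le n$. Let $\eta q^2$ be the rank of the multiplication of $q\times m$ matrices by $m\times q$ matrices. Define a tensor of order $d$ by
\[
  G=\sum_{i,j\in\Z/m}\underbrace{e_{ij}\otimes\dots\otimes e_{ij}}_{d-2}\otimes\, e_i\otimes e_j .
\]
It has $m^2$ terms. If $\eta$ is small, multiplying by $G$ raises the trivial rank bound only by a factor of about $m$.

\begin{proposition}\label{prop:rectangular}
Let $S\in V_1\otimes\dots\otimes V_d$. Suppose that $\dim V_1\le q$, that $\dim V_l\le n$ for $2\le l\le d-2$, and that at least one of $V_{d-1},V_d$ has dimension at most $n$. Then
\[
  \rr(S\boxtimes G)\le(2\eta)^{d-2}\,m\,q\,n^{d-2}.
\]
\end{proposition}

\begin{proof}
Exchanging the last two factors of $G$ gives an isomorphic tensor, so we may assume $\dim V_{d-1}\le n$. Let $E_{a,b}(s)$ be the tensor of order $d$ which is the $s\times s$ identity matrix in the factors $a$ and $b$, the other factors being one-dimensional. It has rank $s$, and $E_{a,b}(s)\boxtimes E_{a,b}(s')\cong E_{a,b}(ss')$.

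View $S$ as a linear map $(V_1\otimes\dots\otimes V_{d-1})^*\to V_d$. Applying this map to the last factor shows that
\[
  S\le E_{1,d}(q)\boxtimes E_{2,d}(n)\boxtimes\dots\boxtimes E_{d-1,d}(n).
\]
Write $G=\sum_jG_j$, where $G_j$ collects the terms with a given $j$. Then
\[
  G_j\le E_{1,2}(m)\boxtimes E_{2,3}(m)\boxtimes\dots\boxtimes E_{d-2,d-1}(m),
\]
as one sees by keeping, in each inner factor of this chain, only the basis vectors whose two indices agree.

For $1\le l\le d-2$, the tensor
\[
  \Delta_l=E_{l,d}(q)\boxtimes E_{l,l+1}(m)\boxtimes E_{l+1,d}(q)
\]
is the matrix multiplication tensor above, of rank $\eta q^2$. The product $\Delta_1\boxtimes\dots\boxtimes\Delta_{d-2}$ consists of the whole chain, of $E_{1,d}(q)$ and $E_{d-1,d}(q)$, and of $E_{l,d}(q^2)$ for $2\le l\le d-2$. Multiply it by $E_{d-1,d}(\lceil n/q\rceil)$ and by $E_{l,d}(\lceil n/q^2\rceil)$ for $2\le l\le d-2$. The result is $\ge S\boxtimes G_j$. Hence
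\[
  \rr(S\boxtimes G_j)\le(\eta q^2)^{d-2}\,\frac{2n}{q}\Bigl(\frac{2n}{q^2}\Bigr)^{d-3}=(2\eta)^{d-2}q\,n^{d-2}.
\]
Now sum over the $m$ values of $j$.
\end{proof}

Call $D\subseteq\Z/m$ \emph{progression-free} if the only solutions of $x+y=2z$ in $D$ have $x=y=z$.

\begin{proposition}\label{prop:directsum}
Let $D\subseteq\Z/m$ be progression-free and let $k=m|D|$. For every $S\in\K^{2^\delta q}\otimes(\K^n)^{\otimes(d-1)}$ we have
\[
  \rr(S^{\oplus k})\le2^{\delta+1}\rho\cdot(2\eta)^{d-2}\,m\,q\,n^{d-2}.
\]
\end{proposition}

\begin{proof}
Identify the first factor with $H\otimes\K^q$, so that operators on $H$ act on $S$. For $f,g\in\K^m$, let $[f,g]$ be the product tensor of order $d$ with $f$ and $g$ in the last two factors, the others being one-dimensional. Put
\[
  S'=\sum_{u,v}P_{uv}\,(A_uB_vS)\boxtimes[e_u,e_v],\qquad
  S''=\sum_{u,v}P_{uv}\,(B_vA_uS)\boxtimes[e_u,e_v].
\]
By Proposition \ref{prop:operators},
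\begin{equation}\label{eq:diagonal}
  S'+S''=2\sum_u(A_uB_uS)\boxtimes[e_u,e_u].
\end{equation}

We first bound the rank of $(S'+S'')\boxtimes G$. Write $P_{uv}=\sum_{\beta=1}^{\rho}f_\beta(u)g_\beta(v)$. Write also $A_u=\sum_x a_x(u)\Pi_x$, where the $\Pi_x$ are the $2^\delta$ projections of rank one given by the common eigenbasis. Then $S'$ is the sum of the $2^\delta\rho$ tensors
\[
  S'_{\beta,x}=\sum_v g_\beta(v)\,(\Pi_xB_vS)\boxtimes[f_{\beta,x},e_v],
  \qquad f_{\beta,x}=\sum_u f_\beta(u)a_x(u)e_u.
\]
The first factor of $S'_{\beta,x}$ can be reduced to $\im\Pi_x\otimes\K^q$, of dimension $q$. Its factor number $d-1$ can be reduced to $\K^n\otimes f_{\beta,x}$, of dimension at most $n$. So Proposition \ref{prop:rectangular} applies to $S'_{\beta,x}$.

In $S''$ the operator applied last is $B_v$. Using the eigenbasis of the $B_v$, we write $S''$ in the same way as a sum of $2^\delta\rho$ tensors. Now the first factor has dimension $q$ and factor number $d$ has dimension at most $n$. Proposition \ref{prop:rectangular} applies again. Thus $(S'+S'')\boxtimes G$ satisfies the asserted rank bound.

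It remains to show that $S^{\oplus k}\le(S'+S'')\boxtimes G$, for which we use the construction of Ruzsa and Szemer\'edi \cite{RS}. By \eqref{eq:diagonal}, the tensor $(S'+S'')\boxtimes G$ is a sum of blocks indexed by $(i,j,u)\in(\Z/m)^3$. Each block is a copy of $2A_uB_uS$, hence isomorphic to $S$. The first $d-2$ factors are graded by $(i,j)$, factor $d-1$ by $(i,u)$, and factor $d$ by $(j,u)$. Project them onto the graded pieces with, respectively,
\[
  i-j\in\{2z: z\in D\},\qquad i-u\in D,\qquad u-j\in D.
\]
Since $(i-u)+(u-j)=i-j$ and $D$ is progression-free, the surviving blocks are those with $(i,j,u)=(u+z,u-z,u)$ and $z\in D$. There are $k$ of them. Doubling is injective on $D$, so each of the pairs $(i,j)$, $(i,u)$, $(j,u)$ determines $(u,z)$. The surviving blocks therefore form a direct sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use two known results.
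\begin{itemize}
\item By Behrend \cite{Beh}, the set $\{1,\dots,\lfloor m/2\rfloor\}$ has a subset $D$ of size $m^{1-o(1)}$ without three-term arithmetic progressions. This $D$ is progression-free in $\Z/m$.
\item By Le Gall \cite{LG}, improving on Coppersmith \cite{Cop}, the multiplication of $q\times m$ by $m\times q$ matrices has rank $q^{2+o(1)}$ for $m\le q^{0.3}$. That is, $\eta=q^{o(1)}$.
\end{itemize}
For $\delta$ divisible by $16$, take
\[
  w=\delta/8,\qquad q=\lceil m^{10/3}\rceil,\qquad k=m|D|,\qquad N_\delta=k\,2^\delta q.
\]
Let $h$ be the binary entropy function, and put $h_1=h(1/8)=0.5435\ldots$ and $h_2=h(1/16)=0.3372\ldots$. As $\delta\to\infty$,
\[
  m=2^{(h_1+o(1))\delta},\quad \rho=2^{(h_2+o(1))\delta},\quad
  k=2^{(2h_1+o(1))\delta},\quad N_\delta=2^{(\nu+o(1))\delta},
\]
where $\nu=1+\frac{16}{3}h_1=3.899\ldots$.

Given a large $n$, choose the least such $\delta$ with $N_\delta\ge n$. Then $N_{\delta-16}<n$, so $n=2^{(\nu+o(1))\delta}$. Since $\frac{20}{3}h_1<\nu$, we have $q^2\le n$ and $k\le n^{1/3}$ for large $n$.

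Split the first factor of $T$ into $k$ subspaces of dimension at most $2^\delta q$. This gives $T=T_1+\dots+T_k$, and by Proposition \ref{prop:directsum}
\[
  \rr(T_c^{\oplus k})\le2(2\eta)^{d-2}\,\frac{\rho m}{k}\,N_\delta\,n^{d-2}
  =n^{d-1-\gamma+o(1)},\qquad \gamma=\frac{h_1-h_2}{\nu}>0.052 .
\]
The error term depends only on $n$ and $d$. Proposition \ref{prop:transfer} now gives
\[
  \rr(T^{\otimes k})^{1/k}\le2^{d+2}\,n^{d-1-\gamma+o(1)},
\]
which is at most $n^{d-1-1/20}$ for large $n$.
\end{proof}

\section{Symmetric and oblique analogues}\label{sec:analogues}

Let $X=v_d(\PP V)$ be the Veronese variety, with $\dim V=n$ and $d\ge3$. A general form in $S^dV$ has border rank at least $n^{d-1}/d!$.

\begin{corollary}
For $n\ge n_0(d)$, every $F\in S^dV$ satisfies
\[
  \rr_X^{\otimes}(F)\le2^{d-1}n^{d-1-1/20}.
\]
\end{corollary}

\begin{proof}
Lift $F$ to $T\in V^{\otimes d}$ and project a decomposition of $T^{\otimes k}$ to $(S^dV)^{\otimes k}$. By polarization, a product of $d$ linear forms has $X$-rank at most $2^{d-1}$. So each projected term has $X^k$-rank at most $2^{(d-1)k}$.
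\end{proof}

A tensor in $(\K^n)^{\otimes3}$ is \emph{oblique} if, in some ordered bases, its support is an antichain for the product order on $[n]^3$. It is \emph{tight} if, in some bases, there are injective functions $\tau_1,\tau_2,\tau_3\colon[n]\to\Z$ with $\tau_1(i_1)+\tau_2(i_2)+\tau_3(i_3)=0$ on the support. Tight tensors are oblique. They are the subject of Strassen's asymptotic rank conjecture, see \cite{CGLVW}, and their supports can have on the order of $n^2$ elements.

\begin{theorem}\label{thm:oblique}
Every oblique tensor in $(\K^n)^{\otimes3}$ has rank $O(n^{1.99})$.
\end{theorem}

The proof realizes arbitrary tensors by short modules, using the estimate of Bernardi and Ranestad for cactus rank \cite{BR}. We place many such modules at general points, in the spirit of \cite{AH}, and compute in all of them by one polynomial multiplication.

Keep $\delta$, $w$ and $\rho$ as in Section \ref{sec:proof}. Let $L\subset\K[x]=\K[x_1,\dots,x_\delta]$ be the space of multilinear polynomials of degree at most $w$.

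\begin{proposition}\label{prop:blocks}
Suppose $2\rho M\le40^\delta$, and let $T_1,\dots,T_M\colon L\times\K^b\to\K^b$ be any bilinear maps. Then the bilinear map
\[
  (f,(y_1,\dots,y_M))\mapsto(T_1(f,y_1),\dots,T_M(f,y_M))
\]
has rank at most $2b\cdot42^\delta$.
\end{proposition}

\begin{proof}
For $p\in\K^\delta$ with maximal ideal $\mm$, put
\[
  R_p=\K[x]\big/\bigl(((x_1-p_1)^2,\dots,(x_\delta-p_\delta)^2)+\mm^{w+1}\bigr).
\]
The space $L$ is translation invariant, so $L\to R_p$ is bijective. Hence $T_u$ defines a linear map $\psi\colon R_p^b\to\K^b$ with $\psi(fy)=T_u(f,y)$. Let $N_{u,p}$ be the quotient of $R_p^b$ by the largest submodule inside $\ker\psi$.

The quotient $N_{u,p}/\mm^{w/2+1}N_{u,p}$ has dimension at most $b\rho$. An element $z\in\mm^{w/2+1}N_{u,p}$ is determined by the map $g\mapsto\psi(gz)$ on $R_p$, and this map vanishes on $\mm^{w/2}$. Therefore $\dim N_{u,p}\le2b\rho$.

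Let $\mathcal P$ be the space of polynomials of degree at most $40$ in each variable. We claim that if $U\subseteq\mathcal P^{2b}$ has codimension at most $b\cdot40^\delta$, then for some $p$ and some $b$ of the $2b$ coordinates the resulting map $U\to R_p^b$ is onto.

To see this, let $\Gamma$ be the connected solvable group generated by the translations, the scalings of the variables and the scalings of the $2b$ coordinates. By Borel's fixed point theorem, the closure of $\Gamma\cdot U$ in the Grassmannian contains a fixed point $U_0$. It is spanned by vectors $x^\alpha e_j$ and is closed under differentiation. If $x_1\cdots x_\delta\,e_j\notin U_0$, then $U_0$ misses all $40^\delta$ monomial multiples of this vector in $\mathcal P^{2b}$. This can happen for at most $b$ indices $j$. On $b$ of the other coordinates, $U_0$ maps onto $R_0^b$. Surjectivity is an open condition, so it holds for some member of $\Gamma\cdot U$. This proves the claim.

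We now choose module maps $\phi_u\colon\K[x]^{2b}\to N_{u,p_u}$ one at a time. The subspace $\mathcal P^{2b}\cap\ker\phi_1\cap\dots\cap\ker\phi_{u-1}$ has codimension at most $2b\rho M\le b\cdot40^\delta$. By the claim, we can choose $p_u$ and $\phi_u$ so that it maps onto $N_{u,p_u}$. In the end $\mathcal P^{2b}$ maps onto $\bigoplus_uN_{u,p_u}$.

So there is a linear map $y\mapsto s(y)\in\mathcal P^{2b}$ such that $\phi_u(s(y))$ is the class of $y_u$ for all $u$. Then $\phi_u(f\,s(y))$ is the class of $fy_u$, and every $T_u(f,y_u)$ is a linear function of $f\,s(y)$. The $2b$ components of $f\,s(y)$ have degree at most $41$ in each variable. We recover them by interpolation from their values on a grid of $42^\delta$ points, and each value costs one multiplication.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oblique}]
Take $\delta$ divisible by $16$ and $w=\delta/8$. Put
\[
  a=\dim L=2^{(h_1+o(1))\delta},\qquad M=\lfloor40^\delta/(2\rho)\rfloor,\qquad k=M^2.
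\]
For large $\delta$ we have $ka\le1500^\delta$ and $42^\delta/(Ma)\le0.92^\delta$. Given a large $n$, choose the greatest such $\delta$ with $1500^\delta\le n$, and let $b=\lceil n/k\rceil\ge a$.

Cut $[n]$ into at most $k$ intervals of length at most $b$. This cuts $[n]^3$ into boxes. Two boxes whose positions differ by a nonzero multiple of $(1,1,1)$ cannot both meet an antichain. So at most $3k^2$ boxes meet the support.

Fix the interval in the first factor. The occupied boxes are then the edges of a bipartite graph on the intervals of the other two factors. Remove matchings with $M$ edges as long as possible. For each such matching, split the first factor into at most $2b/a$ parts of dimension at most $a$. Proposition \ref{prop:blocks} shows that the matching contributes rank at most $4b^2\cdot42^\delta/a$.

The remaining edges are covered by fewer than $2M$ vertices. The boxes at one vertex form a tensor with two factors of dimension at most $b$, which has rank at most $b^2$. Altogether the rank is at most
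\[
  \frac{3k^2}{M}\cdot\frac{4b^2\cdot42^\delta}{a}+2Mkb^2
  \le(kb)^2\Bigl(12\cdot0.92^\delta+\frac2M\Bigr)=O(0.92^\delta n^2).
\]
Since $n=O(1500^\delta)$ and $\log(1/0.92)/\log1500>0.01$, this is $O(n^{1.99})$.
\end{proof}

We return to tensor powers. The number of copies in Theorem \ref{thm:main} has to grow like a power of $n$, as a higher order form of Terracini's argument shows.

\begin{proposition}
For each $k$, a general $T\in W=(\mathbb C^n)^{\otimes d}$ satisfies
\[
  \rr(T^{\otimes k})^{1/k}\ge\frac{n^{d-1}}{dk}.
\]
\end{proposition}

\begin{proof}
Let $r$ be the rank of $T^{\otimes k}$ for general $T$. By generic smoothness, on some open set there is a decomposition of $T^{\otimes k}$ into $r$ terms whose vectors are holomorphic in $T$. Differentiate it $k$ times at one point. The derivatives of $T^{\otimes k}$ span $S^kW$, of dimension at least $n^{dk}/k!$. By the Leibniz rule, the derivatives of one term lie in the span of the tensors obtained by replacing $k$ of its $dk$ vectors. Hence $r\binom{dk}{k}n^k\ge n^{dk}/k!$, and $k!\binom{dk}{k}\le(dk)^k$.
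\end{proof}

We have not optimized the constant $1/20$, and the true size of $\rr^{\otimes}$ remains open. For general $n\times n\times n$ tensors with $n$ large, it lies between $2n-2$ and $n^{1.95}$.

\begin{question}
Is $\rr^{\otimes}(T)\le n^{1+o(1)}$ for all $T\in(\K^n)^{\otimes3}$?
\end{question}

A positive answer would mean that the cactus barrier gives the correct exponent for tensor powers. It would also imply that the exponent of matrix multiplication is $2$.

\begin{question}
Is there $c>0$ such that $\rr^{\otimes}(T)\le n^{(1-c)d}$ for all $d\ge3$, all $n$ large in terms of $d$, and all $T\in(\K^n)^{\otimes d}$?
\end{question}

\end{document}
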